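\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{problem}{Problem}

\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\HT}{\Phi^{\mathrm{ht}}}

\title{Only one notion of area is right for Finsler spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Finsler manifold, Holmes-Thompson volume, Hausdorff measure,
minimal submanifolds, Crofton formula, projective metric.}
\subjclass{53B40; 49Q05, 53C65, 52A21}

\begin{document}

\begin{abstract}
We prove that the Holmes-Thompson area is the only notion of area for which
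totally geodesic submanifolds of Finsler spaces are extremal, the only one that
has Crofton formulas, and the only one that satisfies Ivanov's filling theorem.
The first two statements hold in every dimension and codimension, even if the
area may depend on the ambient norm and is tested only on metrics whose
geodesics are lines. For the Hausdorff measure we show that the filling theorem
fails by exactly the factor $\pi^2/8$, and that the only projective metrics
that are extremal in all their projective extensions are those of the
classical geometries.
\end{abstract}

\maketitle

\section{Introduction}

A Riemannian manifold has one natural volume, while a Finsler manifold has
infinitely many. The usual axioms (see \cite{AT}) are satisfied by the Hausdorff
measure \cite{Busemann:1947}, by Gromov's mass and mass$*$ \cite{Gromov}, by the
volumes of Ivanov \cite{Ivanov:2009} and Bernig \cite{Bernig}, and by the volume
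of Holmes and Thompson. Throughout the paper $\epsilon_k$ is the volume of the
unit ball in $k$-dimensional Euclidean space.

\begin{definition}
For a $k$-dimensional Finsler manifold, the {\it Holmes-Thompson volume\/} is
$1/\epsilon_k$ times the symplectic volume of the set of covectors of norm at
most one. Submanifolds are measured with their induced metrics.
\end{definition}

In \cite{AB} \'Alvarez Paiva and Berck judge a volume by three tests: totally
geodesic submanifolds should be extremal, there should be Crofton formulas, and
the filling theorem of Ivanov should hold. The Holmes-Thompson volume passes all
three (\cite{Berck}, \cite{AF:1998}, \cite{Ivanov:2002}). By computing the
Hausdorff area integrand of a particular family of metrics on $\R^3$, they
showed that the Hausdorff measure fails all three. This removes one competitor,
but it leaves open the question behind their work: do these tests determine the
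volume? We prove that each of them does.

A Finsler metric on a convex open subset of $\R^n$ is {\it projective\/} if its
geodesics are straight lines or, equivalently, if segments are shortest paths.
By a {\it notion of $k$-area\/} we mean any continuous, linearly invariant rule
for measuring $k$-dimensional parallelotopes in $n$-dimensional normed spaces
that gives the usual answer in Euclidean space (Definition~\ref{notion}). It
need not be convex or monotone, and it may depend on the whole ambient norm.

\begin{theorem*}
Let $1 \leq k < n$, and let $\Phi$ be a notion of $k$-area in dimension $n$ that
assigns locally Lipschitz integrands to Finsler metrics. The following are
equivalent.
\begin{enumerate}
\item $\Phi$ is the Holmes-Thompson area.
\item Totally geodesic $k$-dimensional submanifolds of $n$-dimensional Finsler
      manifolds are extremal for $\Phi$.
\item For every projective Finsler metric on $\R^n$, all $k$-planes are
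      extremal for $\Phi$.
\item For every projective Finsler metric on $\R^n$, the area is given by a
      Crofton formula with some signed measure on the space of $(n-k)$-planes.
\end{enumerate}
\end{theorem*}

The Lipschitz condition holds for all the volumes named above, and it is not
needed to deduce (1) from (4). That (1) implies (2) is the theorem of Berck
\cite{Berck}, and that it implies (4) is due to \'Alvarez Paiva and Fernandes
\cite{AF:1998, AF:2007}. What we prove are the converses.

The closest earlier characterization is that of Ludwig \cite{Ludwig}, who singled
out the Holmes-Thompson area of hypersurfaces in normed spaces by a valuation
property. We assume no additivity of this kind. It is also known that the
measure on flats obtained by intersecting hyperplanes leads to the
Holmes-Thompson area (Schneider and Wieacker \cite{SW}), but in (4) nothing is
assumed about how the measure depends on the metric. Schneider
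\cite{Schneider:2001} found obstructions to Crofton formulas for the Hausdorff
measure in non-smooth normed spaces. Our theorem cannot be seen in normed
spaces, where planes are extremal for every smooth area integrand.

The idea of the proof is to add to a norm a {\it plane wave\/}
$f(\xi(x))|\xi(v)|$, where $\xi$ is a linear form and $f \geq 0$. The result is
projective, and the extremality of planes restricts the way the area can change
when $|\xi|$ is added to the norm. Doing this with $k+1$ independent forms shows
that the area is a polynomial in the norm, and identifies the polynomial. Plane
waves are not smooth, so after the preliminaries of Section~\ref{notions-section}
we introduce in Section~\ref{weak-section} a form of extremality that survives
uniform limits. The theorem, and the characterization by Ivanov's filling
theorem, are proved in Section~\ref{waves-section}.

In Section~\ref{discs-section} we superpose plane waves to measure how badly
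other volumes fail. For the Hausdorff measure, a flat $k$-disc in a projective
space can be larger than a competing disc by any factor less than
$k!\,\epsilon_k^2/4^k$. This grows exponentially with $k$, and its value $\pi^2/8$
for $k=2$ is optimal. Section~\ref{nonsymmetric-section} extends the
characterization by totally geodesic submanifolds to non-symmetric metrics.
Section~\ref{rigidity-section} contains a rigidity theorem for the Hausdorff
measure, together with a stronger statement that we have not been able to prove.

\section{Notions of area}\label{notions-section}

A Finsler metric is a continuous function on a tangent bundle, smooth off the
zero section, that restricts to each tangent space as a norm whose square has
positive-definite Hessian away from the origin. Except in
Section~\ref{nonsymmetric-section}, norms are symmetric. Norms and seminorms carry
the topology of locally uniform convergence. We fix integers $1 \leq k < n$.

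\begin{definition}\label{notion}
A {\it notion of $k$-area\/} in dimension $n$ is a continuous function
$\Phi(\varphi,a)$ of a norm $\varphi$ on $\R^n$ and a simple $k$-vector $a$ such
that
\begin{enumerate}
\item[(i)] $\Phi(\varphi,ta) = |t|\,\Phi(\varphi,a)$ for all real $t$;
\item[(ii)] $\Phi(\varphi \circ g,a) = \Phi(\varphi,ga)$ for all
            $g \in GL(n,\R)$;
\item[(iii)] $\Phi(\varphi,\cdot)$ is the Euclidean $k$-area if $\varphi$ is
             Euclidean.
\end{enumerate}
It is a {\it definition of volume\/} if, moreover, it is nondecreasing in
$\varphi$ and depends only on the restriction of $\varphi$ to the plane of $a$.
\end{definition}

By (ii), each Finsler metric $\varphi$ on an $n$-dimensional manifold has an area
integrand $\Phi_\varphi(x,a) = \Phi(\varphi(x,\cdot),a)$. By (i) and (ii),
\begin{equation}\label{homogeneity}
\Phi(t\varphi,a) = t^k\,\Phi(\varphi,a) \qquad (t > 0).
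\end{equation}
If $\Phi$ is nondecreasing in $\varphi$, then (\ref{homogeneity}) makes it locally
Lipschitz in $\varphi$. It is then locally Lipschitz in $a \neq 0$ by (ii), and so
all the integrands $\Phi_\varphi$ are locally Lipschitz. Two examples that depend
on the ambient norm are the Minkowski content of hypersurfaces and the convex
envelope in $\Lambda^k\R^n$ of a definition of volume.

We write $\HT$ for the Holmes-Thompson area. If
$a = v_1 \wedge \cdots \wedge v_k$, then $\epsilon_k \HT(\varphi,a)$ is the
Lebesgue measure of the convex subset of $\R^k$ with support function
$t \mapsto \varphi(t_1v_1 + \cdots + t_kv_k)$. This is defined and continuous for
seminorms as well. Since the convex set lies in a box,
\begin{equation}\label{box}
\epsilon_k\HT(\varphi,v_1 \wedge \cdots \wedge v_k) \leq
2^k\varphi(v_1)\cdots\varphi(v_k).
\end{equation}

For a seminorm $z$ we define the difference operator
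$$
\Delta_z \Phi(\varphi,a) = \Phi(\varphi + z,a) - \Phi(\varphi,a),
$$
and we write $\Delta_\xi$ for $\Delta_{|\xi|}$ when $\xi$ is a linear form. These
operators commute.

\begin{lemma}\label{HT-lemma}
For any norm $\varphi$ and any linear forms $\xi_i$,
\begin{align}
\Delta_{\xi_1} \cdots \Delta_{\xi_k} \HT(\varphi,a) &=
   \frac{2^k}{\epsilon_k}\, |\xi_1 \wedge \cdots \wedge \xi_k(a)|,
   \label{HT-difference}\\
\HT\bigl(|\xi_1| + \cdots + |\xi_N|,a\bigr) &=
   \frac{2^k}{\epsilon_k} \sum_{i_1 < \cdots < i_k}
   |\xi_{i_1} \wedge \cdots \wedge \xi_{i_k}(a)|. \label{zonotope}
\end{align}
\end{lemma}

\begin{proof}
Adding $|\xi|$ to the norm adds to the convex set above the segment $[-u,u]$, where
$u = (\xi(v_1),\ldots,\xi(v_k))$. Both formulas follow from the expansion of the
volume of a Minkowski sum in mixed volumes, because the mixed volume of $k$ segments
$[-u_i,u_i]$ is $2^k|\det(u_1,\ldots,u_k)|/k!$ (see \cite[Chapter~5]{Schneider:book}).
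\end{proof}

A seminorm is {\it zonoidal\/} if it is a limit of finite sums
$|\xi_1| + \cdots + |\xi_N|$. The Euclidean norm $\|\cdot\|$ is zonoidal, and so is
every norm on $\R^2$. Every smooth even function on the sphere can be written as
$v \mapsto \int_{S^{n-1}} |\langle \xi,v\rangle|\, m(\xi)\,d\xi$ with $m$ continuous
(\cite[Section~3.5]{Schneider:book}). Adding a large constant to $m$ gives the
following classical fact.

\begin{lemma}\label{zonoid-lemma}
If a norm $\varphi$ is smooth away from the origin, then
$\varphi + \lambda\|\cdot\|$ is zonoidal for all sufficiently large $\lambda$.
\end{lemma}

\section{Weakly projective integrands}\label{weak-section}

A {\it $k$-integrand\/} on $\R^n$ is a continuous function $\Psi(x,a)$ of a point
and a simple $k$-vector with $\Psi(x,ta) = |t|\Psi(x,a)$. A submanifold $N$ is
{\it extremal\/} if $t \mapsto \int_{N_t}\Psi$ has derivative zero at $t=0$ for
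every smooth variation $N_t$ of compact support. A {\it flat disc\/} is a
$k$-dimensional solid ellipsoid, and its {\it competitors\/} are the smoothly
embedded $k$-discs with the same boundary. We say that $\Psi$ has a {\it Crofton
formula\/} if there is a locally finite signed measure $\mu$ on the space of affine
$(n-k)$-planes such that
$$
\int_N \Psi = \int \#(N \cap \Lambda)\, d\mu(\Lambda)
$$
for every compact $k$-dimensional submanifold $N$, with or without boundary.

Choose linear coordinates $(x,y) \in \R^k \times \R^{n-k}$ on $\R^n$. For a matrix
$p$ with columns $p_1,\ldots,p_k \in \R^{n-k}$ put
$$
a(p) = (e_1 + p_1) \wedge \cdots \wedge (e_k + p_k), \qquad
L(x,y,p) = \Psi\bigl((x,y),a(p)\bigr).
$$
We shall vary all the planes $y = c + px$ at once. Let
$\eta : \R^k \to \R^{n-k}$ be smooth and supported in the interior of a ball $B$,
let $\chi(c,p)$ be smooth with compact support, and set
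\begin{equation}\label{averaged-area}
A(t) = \iint \chi(c,p) \int_B
L\bigl(x,\, c + px + t\eta(x),\, p + tD\eta(x)\bigr)\, dx\, dc\, dp .
\end{equation}
For fixed $x$, the substitution $y = c + px + t\eta$, $q = p + tD\eta$ has Jacobian
one, and it gives
$$
A(t) = \int_B \iint L(x,y,q)\,
\chi\bigl(y - (q - tD\eta)x - t\eta,\; q - tD\eta\bigr)\, dy\, dq\, dx .
$$
Thus $A$ is smooth, and $A'(0)$ is the integral of $L$ against a smooth function of
compact support that does not depend on $\Psi$.

\begin{definition}
A $k$-integrand is {\it weakly projective\/} if $A'(0) = 0$ for all linear
coordinates and all $\eta$ and $\chi$.
\end{definition}

By the preceding remark, {\it a locally uniform limit of weakly projective
integrands is weakly projective.}

Integrands can be smoothed in the following way. Let $\rho_j$ be smooth probability
densities on the group of orientation-preserving Euclidean motions, with supports
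shrinking to the identity, and put
\begin{equation}\label{smoothing}
\Psi_j = \int \rho_j(g)\, g^*\Psi \, dg .
\end{equation}
The $\Psi_j$ converge locally uniformly to $\Psi$. They are smooth for $a \neq 0$
because the group acts transitively on the pairs formed by a point and a unit simple
$k$-vector.

\begin{proposition}\label{three-tests}
Each of the following conditions implies that a $k$-integrand $\Psi$ is weakly
projective.
\begin{enumerate}
\item[(a)] $\Psi$ is locally Lipschitz for $a \neq 0$ and all $k$-planes are extremal.
\item[(b)] No flat disc has larger $\Psi$-area than one of its competitors.
\item[(c)] $\Psi$ has a Crofton formula.
\end{enumerate}
\end{proposition}

\begin{proof}
Under (a), the difference quotients at $t=0$ of the inner integral in
(\ref{averaged-area}) are uniformly bounded on the support of $\chi$ and tend to
zero. Dominated convergence gives $A'(0)=0$.

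Under (b), $A$ has a minimum at $t = 0$ whenever $\chi \geq 0$, and every test
function is a difference of two nonnegative ones.

For smooth measures, the extremality of planes under (c) is known from \cite{GS} and
\cite{AF:2007}. Here is a direct argument that covers the general case. The integrand
$\Psi_j$ has a Crofton formula whose measure $\mu_j$ is the corresponding average of
$\mu$. This measure has a continuous density with respect to the motion-invariant
measure $\mu_0$. The same is true of the average of $|\mu|$, which justifies the use
of Fubini's theorem. Let $N_t$ be a variation, with fixed boundary, of a flat disc
$N_0$. For almost every $\Lambda$, the number $\#(N_0 \cap \Lambda)$ is zero or one and
has the same parity as $\#(N_t \cap \Lambda)$. Hence
$\#(N_t \cap \Lambda) \geq \#(N_0 \cap \Lambda)$, and for small $t$
$$
\Bigl| \int_{N_t}\Psi_j - \int_{N_0}\Psi_j \Bigr| \leq
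C_j \int \bigl(\#(N_t \cap \Lambda) - \#(N_0 \cap \Lambda)\bigr)\, d\mu_0(\Lambda).
$$
By the Euclidean Crofton formula, the right-hand side is a multiple of the difference
of the Euclidean areas of $N_t$ and $N_0$, which is $O(t^2)$. So $\Psi_j$ satisfies
(a), and we let $j$ tend to infinity.
\end{proof}

\section{Plane waves and the uniqueness theorem}\label{waves-section}

Let us call {\it projective semimetric\/} a continuous function $\psi(x,v)$ on
$\R^n \times \R^n$ that is a seminorm in $v$ and for which segments are shortest
paths. Any norm is an example. So is a {\it plane wave\/}
$$
f(\xi(x))\,|\xi(v)|,
$$
where $\xi$ is a linear form and $f \geq 0$ is continuous. Indeed, the length of a path
from $x$ to $x'$ is at least $\bigl|\int_{\xi(x)}^{\xi(x')} f\bigr|$, with equality for
the segment. Sums and averages of projective semimetrics are again projective
semimetrics. Superpositions of plane waves are instances of Busemann's construction of
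projective metrics from measures on the space of hyperplanes \cite{Busemann:1961}.

\begin{lemma}\label{approximation}
Every projective semimetric is a locally uniform limit of projective Finsler metrics
on $\R^n$.
\end{lemma}

\begin{proof}
Smooth $\psi$ as in (\ref{smoothing}). The resulting $\psi_j$ are projective
semimetrics and are smooth off the zero section. The Hessian in $v$ of
$\psi_j(x,v) + \|v\|/j$ is positive in all directions transverse to $v$, so this
function is a projective Finsler metric.
\end{proof}

\begin{theorem}\label{uniqueness}
Let $\Phi$ be a notion of $k$-area in dimension $n$. If $\Phi_\varphi$ is weakly
projective for every projective Finsler metric $\varphi$ on $\R^n$, then $\Phi = \HT$.
\end{theorem}

The hypothesis enters only through the following lemma.

\begin{lemma}\label{key-lemma}
Let $\Phi$ be as in Theorem~\ref{uniqueness}, let $\varphi$ be a norm, and let $(x,y)$ be
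linear coordinates on $\R^n$. If $\xi_i$ denotes the coordinate function $x_i$, then
$\Delta_{\xi_i}\Phi(\varphi,a(p))$ does not depend on the column $p_i$.
\end{lemma}

\begin{proof}
We may take $i = 1$. Let $f \geq 0$ be continuous, with $f(0) = 0$ and $f(1) = 1$. By
Lemma~\ref{approximation} and the continuity of $\Phi$, the area integrand of
$\varphi(v) + f(x_1)|\xi_1(v)|$ is weakly projective. Its Lagrangian
$$
L(x_1,p) = \Phi\bigl(\varphi + f(x_1)|\xi_1|,\, a(p)\bigr)
$$
depends only on $x_1$ and $p$.

Let $\tilde L$ be the convolution of $L$, in the variable $p$, with a smooth function of
compact support. Given a matrix $q$, we can choose $\chi$ so that
(\ref{averaged-area}) reads $A(t) = \int_B \tilde L(x_1,q + tD\eta)\,dx$. Therefore
$$
0 = A'(0) = \sum_{j=1}^k \int
\frac{\partial \tilde L}{\partial p_j}(x_1,q) \cdot
\frac{\partial \eta}{\partial x_j}\, dx .
$$
The terms with $j \geq 2$ vanish upon integration in $x_j$. Since $\eta$ is arbitrary,
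$\partial \tilde L/\partial p_1$ does not depend on $x_1$. It follows that
$\tilde L(1,p) - \tilde L(0,p)$ does not depend on $p_1$. Letting the convolution kernel
tend to a point mass, we get the same conclusion for
$L(1,p) - L(0,p) = \Delta_{\xi_1}\Phi(\varphi,a(p))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{uniqueness}]
{\it Differences of order $k$.} Let $\xi_1,\ldots,\xi_k$ be linearly independent, and take
them as the coordinates $x_1,\ldots,x_k$. For each $i$, the function
$\Delta_{\xi_1}\cdots\Delta_{\xi_k}\Phi(\varphi,a(p))$ is a linear combination of functions
$\Delta_{\xi_i}\Phi(\varphi',a(p))$, with various norms $\varphi'$. By
Lemma~\ref{key-lemma} it depends on none of the columns of $p$. The $a(p)$ are precisely the
simple $k$-vectors on which $\xi_1 \wedge \cdots \wedge \xi_k$ equals one. By homogeneity and
continuity in $a$,
\begin{equation}\label{order-k}
\Delta_{\xi_1}\cdots\Delta_{\xi_k}\Phi(\varphi,a) =
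c(\varphi;\xi_1,\ldots,\xi_k)\, |\xi_1 \wedge \cdots \wedge \xi_k(a)|
\end{equation}
for all simple $a$, with a coefficient that does not depend on $a$.

\smallskip
{\it Differences of order $k+1$.} Let $\xi_0,\ldots,\xi_k$ be linearly independent. Using
(\ref{order-k}) in two ways, we find numbers $\alpha$ and $\beta$ such that, for all $a$,
$$
\Delta_{\xi_0}\cdots\Delta_{\xi_k}\Phi(\varphi,a) =
\alpha\,|\xi_1 \wedge \cdots \wedge \xi_k(a)| =
\beta\,|\xi_0 \wedge \cdots \wedge \xi_{k-1}(a)| .
$$
The kernel of $\xi_0$ contains a simple $k$-vector on which
$\xi_1 \wedge \cdots \wedge \xi_k$ is not zero, so $\alpha = 0$. Because $k < n$, independent
$(k+1)$-tuples are dense, and hence $\Delta_{\xi_0}\cdots\Delta_{\xi_k}\Phi = 0$ for all
linear forms $\xi_0,\ldots,\xi_k$.

\smallskip
{\it The coefficient is constant.} We have just shown that the coefficient in
(\ref{order-k}) is unchanged when any $|\xi_0|$ is added to $\varphi$. By continuity, it is
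unchanged when any zonoidal seminorm is added. If $\varphi$ is smooth and $\lambda$ is large,
Lemma~\ref{zonoid-lemma} shows that $\varphi + \lambda\|\cdot\|$ is obtained in this way both
from $\varphi$ and from $\|\cdot\|$. Smooth norms are dense, so the coefficient does not depend
on $\varphi$. By the invariance (ii), it is then unchanged when every $\xi_i$ is replaced by
$\xi_i \circ g$. Since $GL(n,\R)$ is transitive on independent $k$-tuples, the coefficient is a
constant $c$.

\smallskip
{\it Conclusion.} Put $\Theta = \Phi - 2^{-k}\epsilon_k c\,\HT$. By (\ref{HT-difference}) and
continuity, $\Theta$ is annihilated by every product of $k$ operators $\Delta_\xi$. If $z$ is a
finite sum of seminorms $|\xi|$, the identity
$$
\Delta_{z' + z''} = \Delta_{z'} + \Delta_{z''} + \Delta_{z'}\Delta_{z''}
$$
expresses $\Delta_z^k$ as a sum of products of at least $k$ such operators. Thus
$\Delta_z^k\Theta = 0$, and by continuity this holds for every zonoidal $z$. In other words,
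$$
j \longmapsto \Theta(\varphi + jz,a) \qquad (j = 0,1,2,\ldots)
$$
is a polynomial of degree less than $k$.

If $\varphi = z$ is a zonoidal norm, this polynomial equals $(1+j)^k\,\Theta(z,a)$ by
(\ref{homogeneity}). So $\Theta$ vanishes on zonoidal norms. If $\varphi$ is smooth and $z$ is a
large multiple of $\|\cdot\|$, the polynomial therefore vanishes for all $j \geq 1$, and hence
for $j=0$. By continuity $\Theta = 0$, and the normalization (iii) gives $\Phi = \HT$.
\end{proof}

The passage from zonoids to smooth bodies by polynomiality is a familiar device in the theory of
valuations (compare \cite{GW}). Here the polynomiality comes from the Euler-Lagrange equations.

\begin{proof}[Proof of the theorem in the introduction]
As we recalled there, (1) implies (2) and (4). Since the planes of a projective metric are totally
geodesic, (2) implies (3). By Proposition~\ref{three-tests} and Theorem~\ref{uniqueness}, each of
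(3) and (4) implies (1).
\end{proof}

We turn to the third test. Let us say that a definition of two-dimensional volume has the
{\it filling property\/} if the following holds. Whenever $\varphi$ is a Finsler metric on the closed
$2$-disc with a unique geodesic between any two points, and $\psi$ is a Finsler metric on the disc in
which distances between boundary points are no smaller, the area of $\psi$ is at least that of
$\varphi$. Ivanov's theorem \cite{Ivanov:2002, Ivanov:2011} states that the Holmes-Thompson volume has
this property.

\begin{corollary}\label{filling}
The Holmes-Thompson volume is the only definition of two-dimensional volume with the filling property.
\end{corollary}

\begin{proof}
In a projective Finsler metric on $\R^3$, a flat disc has unique geodesics and its boundary distances
are the ambient ones. Those of a competitor cannot be smaller. The filling property therefore gives
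condition (b) of Proposition~\ref{three-tests}, and Theorem~\ref{uniqueness} applies with $k=2$ and $n=3$.
\end{proof}

Burago and Ivanov \cite{BI} showed that for some norms on $\R^4$ the Holmes-Thompson $2$-area does not
extend to a convex function on $\Lambda^2\R^4$. Since we allow dependence on the ambient norm, the theorem
shows that this defect has no remedy: any convex substitute, such as the convex envelope, loses the
extremality of totally geodesic surfaces.

\section{How far flat discs are from minimizing}\label{discs-section}

In this section $\Phi$ is a definition of volume. For a norm $z$ on $\R^k$, let $r(z)$ be the ratio of its
$\Phi$-volume to its Holmes-Thompson volume. The function $r$ is continuous and depends only on the isometry
class of $z$. By monotonicity and John's theorem, it is bounded and bounded away from zero. It follows that
$\Phi$ extends continuously to seminorms, with value zero when the seminorm is degenerate on the plane of $a$.
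We write $\ell_1$ for the norm $|v_1| + \cdots + |v_k|$.

\begin{theorem}\label{gap}
Let $z$ be a zonoidal norm on $\R^k$ and let
$$
C < \max\left\{ \frac{r(z)}{r(\ell_1)},\; \frac{r(\ell_1)}{r(z)} \right\}.
$$
There is a projective Finsler metric on $\R^n$ in which the $\Phi$-area of some flat disc is more than $C$
times that of one of its competitors.
\end{theorem}

The metric will be built from hyperplanes that are evenly spread where they meet one disc and bunched into
thin walls where they meet a parallel disc. The use of walls to discretize a Finsler metric, with area
concentrated at the crossings, appears in Cossarini's work \cite{Cossarini}.

\begin{proof}
By continuity we may assume that $z = |\xi_1| + \cdots + |\xi_N|$, where the $\xi_i$ are linear forms on $\R^k$
that are linearly independent over the rationals. By Lemma~\ref{approximation}, it is enough to construct a
projective semimetric. We do this on $\R^{k+1}$, since it can then be pulled back to $\R^n$ by a projection.

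Let $0 < \beta < 1$, and let $f \geq 0$ be a continuous function on $\R/\Z$ with integral one and support in
$[0,\beta]$. For $\delta > 0$, a point $(x,y)$ and a vector $(v,w)$ in $\R^k \times \R$, put
$$
\psi(x,y;v,w) = \sum_{i=1}^N \int_0^1
f\Bigl(\frac{\xi_i(x)}{\delta} + sy\Bigr)\, |\xi_i(v) + \delta s w|\, ds .
$$
This is a superposition of plane waves, and so it is a projective semimetric. Let $B \subset \R^k$ be a ball of
Lebesgue measure one. We compute the areas of the three pieces of the boundary of $B \times [0,1]$, omitting the
argument $e_1 \wedge \cdots \wedge e_k$ from $\Phi$ and $\HT$.

On the top, $B \times \{1\}$, the induced norm is $z$. Its area is $r(z)\HT(z)$.

On the side, $\partial B \times [0,1]$, the vertical unit vector has length at most $N\delta\max f$, while the
lengths of horizontal unit vectors are bounded independently of $\delta$. By (\ref{box}), the area of the side tends
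to zero with $\delta$.

On the bottom, $B \times \{0\}$, the induced seminorm is $\sum f(\xi_i(x)/\delta)|\xi_i|$. As $\delta \to 0$, the image
of the Lebesgue measure of $B$ under $x \mapsto (\xi_i(x)/\delta)_i$ converges weakly to the Haar measure of the torus
$T = (\R/\Z)^N$. This is checked on characters, using rational independence and the Riemann-Lebesgue lemma. The area of
the bottom therefore tends to
$$
I = \int_T \Phi(z_\theta)\, d\theta, \qquad \text{where } z_\theta = \sum_{i=1}^N f(\theta_i)|\xi_i| .
$$
Let $E \subset T$ be the set where exactly $k$ of the $\theta_i$ lie in $[0,\beta]$. Formula (\ref{zonotope}) gives
$$
\int_T \HT(z_\theta)\, d\theta = \HT(z), \qquad
\int_E \HT(z_\theta)\, d\theta = (1-\beta)^{N-k}\,\HT(z).
$$
For $\theta \in E$, the seminorm $z_\theta$ is either degenerate or isometric to $\ell_1$. Since $r$ is bounded, $I$ tends
to $r(\ell_1)\HT(z)$ as $\beta \to 0$.

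Choosing first $\beta$ and then $\delta$ small, we make the side negligible and the ratio of the bottom to the top as close
as we please to $r(\ell_1)/r(z)$. Both are flat discs. Each of them, together with the side and with the corner slightly
rounded, is a competitor of the other.
\end{proof}

All norms on the plane are zonoidal, so we obtain a stable form of Corollary~\ref{filling}.

\begin{corollary}
If a definition of two-dimensional volume has the filling property up to a factor $C \geq 1$, then it lies between $C^{-1}$
and $C$ times a constant multiple of the Holmes-Thompson volume.
\end{corollary}

For the Hausdorff measure, Busemann's theorem \cite{Busemann:1947} gives $r(z) = \epsilon_k^2/\vol(K)\vol(K^\circ)$, where $K$ is
the unit ball of $z$ and $K^\circ$ is its polar. Thus $r = 1$ for the Euclidean norm, and
$$
r(\ell_1) = C_k := \frac{k!\,\epsilon_k^2}{4^k} \sim \sqrt{\frac{2}{\pi k}}\, \Bigl(\frac{\pi}{2}\Bigr)^k .
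$$

\begin{corollary}
For every $C < C_k$ there is a projective Finsler metric on $\R^n$ in which the Hausdorff measure of some flat $k$-disc is more than
$C$ times that of a competitor. For $k = 2$ the constant $C_2 = \pi^2/8$ cannot be increased, and it is the smallest factor up to
which the Hausdorff measure has the filling property.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{gap} to the Euclidean norm. In the plane, the inequalities of Blaschke-Santal\'o and Mahler say that
$8 \leq \vol(K)\vol(K^\circ) \leq \pi^2$, that is, $1 \leq r \leq \pi^2/8$. Together with Ivanov's theorem, they give the filling
property up to the factor $\pi^2/8$.
\end{proof}

The Crofton formula for hypersurfaces in \cite{AB} has a positive measure, so flat discs of codimension one minimize the
Holmes-Thompson area. Hence $C_k$ is also optimal for $n = k+1$ whenever Mahler's inequality
$\vol(K)\vol(K^\circ) \geq 4^k/k!$ holds in dimension $k$. For $k=3$ that inequality is proved in \cite{IS}.

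\section{Non-symmetric metrics}\label{nonsymmetric-section}

We now allow Finsler metrics that are only positively homogeneous. Such a norm on $\R^k$ is the support function of a convex body
$K$, its unit co-disc, which has the origin in its interior. A definition of volume becomes a function $V$ on these bodies that is
nondecreasing under inclusion, satisfies $V(gK) = |\det g|\,V(K)$, and equals one on the Euclidean unit ball. As before, $V$ is
locally Lipschitz in the support function. The Holmes-Thompson volume is $V(K) = \vol(K)/\epsilon_k$.

\begin{theorem}\label{nonsymmetric}
Let $k \geq 2$. If the totally geodesic hypersurfaces of all $(k+1)$-dimensional Finsler manifolds, symmetric or not, are extremal
for $V$, then $V$ is the Holmes-Thompson volume.
\end{theorem}

The proof uses a shadow system in the sense of Rogers and Shephard \cite{RS}. Call a body {\it regular\/} if it has the origin in its
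interior and its boundary is smooth with positive curvature. Write the points of $\R^k$ as $p = (p_1,p')$. If $K$ is regular and
$(g(p'),p')$ is the midpoint of its chord over $p'$, we set
$$
K_s = \bigl\{ (p_1 + (s-1)g(p'),\, p') : p \in K \bigr\} \qquad (-1 \leq s \leq 1).
$$
Then $K_1 = K$, the body $K_{-1}$ is its mirror image, and $K_0$ is its Steiner symmetral.

\begin{lemma}
The function $g$ has a smooth extension to $\R^{k-1}$, and all the bodies $K_s$ are regular.
\end{lemma}

\begin{proof}
Over the interior of the projection of $K$, the boundary consists of the graphs of two smooth functions $b_- < b_+$. The top of $K_s$
is the graph of $\frac{1+s}{2}b_+ - \frac{1-s}{2}b_-$, whose Hessian is negative definite, and the bottom is treated in the same way.

At a point where $\partial K$ is tangent to the direction of the $p_1$-axis, a defining function of $K$ has a zero of order exactly two
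in $p_1$. By the Malgrange preparation theorem, $K$ is given near this point by $(p_1 - \tilde g(p'))^2 \leq m(p')$, with $\tilde g$ and
$m$ smooth and $dm \neq 0$. The functions $\tilde g$ extend $g$, and a partition of unity glues them together. Near the corresponding point,
$K_s$ is given by $(p_1 - s\tilde g)^2 \leq m$. At that point the Hessian of this defining function is
$2\,d(p_1 - s\tilde g)^2 - D^2m$, and the tangent space is $\{dm = 0\}$. So the curvature is positive exactly when $-D^2m$ is positive
definite on the kernel of $dm$ in $\R^{k-1}$, a condition that does not involve $s$.

Finally, the chord over $p'=0$ has the origin in its interior for $s = \pm 1$, and hence for all $s$ in between.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nonsymmetric}]
Let $K$ be regular. Write $K_s = \{\rho_s \leq 0\}$, where $\rho_s(p)$ is smooth in $(s,p)$ and has positive-definite Hessian in $p$. Such a
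function is obtained from the square of the gauge of $K_s$ by smoothing it near the origin and subtracting one. On
$(-1,1) \times \R^{k-1} \times \R$, with coordinates $(x_1,x',y)$ and momenta $(p_1,p',q)$, consider the Hamiltonian
$$
H = \rho_{x_1}(p) + \bigl(q - \varepsilon g(p')\bigr)^2 .
$$
For a small fixed $\varepsilon > 0$, the sets $\{H \leq 0\}$ are regular bodies in the cotangent spaces. They are the unit co-discs of a Finsler
metric $\varphi(x_1;v,w)$, whose geodesics are the projections of the trajectories of $H$ on the level $H = 0$. The momenta $p'$ and $q$ are
conserved, and hence so is $\dot y = 2(q - \varepsilon g(p'))$. It follows that the hypersurface $y = 0$ is totally geodesic.

Let $h_s$ be the support function of $K_s$, and let $p$ be the point of $K_s$ where a given $v \neq 0$ attains its maximum. On the co-disc at
$x_1 = s$, the maximum of $(v,0)$ is attained at $(p,\varepsilon g(p'))$. Therefore
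$$
\varphi(s;v,0) = h_s(v), \qquad
\frac{\partial \varphi}{\partial w}(s;v,0) = \varepsilon g(p'), \qquad
\frac{\partial h_s}{\partial s}(v) = v_1\, g(p').
$$
Take test functions $\eta$ on $(-1,1)$ and $\chi$ on $\R^{k-1}$ with $\int\chi = 1$, and let $R \geq 1$. By these three formulas, the norm induced on
the graph $y = t\,\eta(x_1)\chi(x'/R)$ differs by $O(t^2 + |t|/R)$ from $h_s$, where $s = x_1 + \varepsilon t\,\eta'(x_1)\chi(x'/R)$.

The function $W(s) = V(K_s)$ is Lipschitz, and the support of the variation has measure $O(R^{k-1})$. By extremality and dominated convergence,
$$
\varepsilon R^{k-1} \int_{-1}^1 W'(s)\,\eta'(s)\, ds = O(R^{k-2}).
$$
Letting $R \to \infty$, we see that $W$ is affine. Since $W(-1) = W(1)$, it is constant. Thus $V(K)$ is unchanged by Steiner symmetrization in any
hyperplane through the origin. By the lemma this can be repeated, and suitable iterated symmetrals of $K$ converge to the centered ball of the same
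volume (\cite[Section~10.3]{Schneider:book}). Hence $V(K) = \vol(K)/\epsilon_k$ for regular bodies, and by continuity for all bodies.
\end{proof}

\section{A rigidity theorem for the Hausdorff measure}\label{rigidity-section}

We return to symmetric metrics and ask which projective spaces are extremal for the Hausdorff measure for intrinsic reasons. Let $\varphi$ be a
projective Finsler metric on a convex open set $\Omega \subset \R^k$, with $k \geq 2$. An {\it extension\/} of $\varphi$ is a projective Finsler metric
$F(x,y;v,w)$ on a convex open subset of $\Omega \times \R$ that induces $\varphi$ on the hyperplane $y = 0$.

\begin{theorem}\label{rigidity}
The hyperplane $y = 0$ is extremal for the Hausdorff measure in every extension of $\varphi$ if and only if $\varphi$ is Riemannian of constant curvature
or is locally isometric to a normed space.
\end{theorem}

Write $X = \sum v_i\,\partial/\partial x_i$, and let
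$$
\sigma(x) = k\epsilon_k \Bigl( \int_{S^{k-1}} \varphi(x,v)^{-k}\, dv \Bigr)^{-1}
$$
be the density of the Hausdorff measure of $\varphi$.

\begin{lemma}\label{S-lemma}
The hyperplane is extremal in every extension if and only if $X(\sigma^2\varphi^{-k-1}) = 0$.
\end{lemma}

\begin{proof}
Given an extension $F$, put $u(x,v) = F_w(x,0;v,0)$. Since the lines of the hyperplane are geodesics, $F_y(x,0;v,0) = Xu$. The metric induced on the graph
$y = t\eta(x)$ is therefore $\varphi + tX(\eta u) + O(t^2)$. Differentiating the formula for $\sigma$ and integrating by parts, we find that the first
variation of the Hausdorff measure is
\begin{equation}\label{first-variation}
-\frac{1}{\epsilon_k} \int \eta(x) \int_{S^{k-1}} u\; X(\sigma^2\varphi^{-k-1})\, dv\, dx .
\end{equation}
This proves that the condition is sufficient.

For the converse, we first produce one extension near any given point:
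$$
F_0(x,y;v,w) = \int_{\R^k} \rho(b)\, \varphi(x + yb,\, v + wb)\, db,
$$
where $\rho$ is a smooth probability density of compact support. Segments are shortest paths because $F_0$ is an average of pull-backs of $\varphi$ by linear
maps. Smoothness is clear near vectors $(v,0)$ with $v \neq 0$, and for $w \neq 0$ it follows by taking $v + wb$ as the variable of integration. The Hessian of
$F_0$ at $(v,w)$ vanishes in a direction $(\dot v,\dot w)$ only if $(v + wb) \wedge (\dot v + \dot w b) = 0$ for an open set of $b$, and this forces
$(\dot v,\dot w)$ to be a multiple of $(v,w)$. So $F_0$ is an extension.

Now let $\gamma$ be a smooth odd function on $S^{k-1}$, and let $\chi$ be an even test function on $\R$ with $\chi(0) = 1$. The function
$$
h(v,w) = w\,\gamma(v/\|v\|)\,\chi(w/\|v\|),
$$
extended by zero where $v = 0$, is even, homogeneous of degree one, smooth away from the origin, and independent of the base point. The condition that lines be
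geodesics is linear in the metric. Hence, for small $\varepsilon$, $F_0 + \varepsilon h$ is an extension near the given point, and its function $u$ differs from
that of $F_0$ by $\varepsilon\gamma$. By (\ref{first-variation}), the odd function $X(\sigma^2\varphi^{-k-1})$ is orthogonal to every odd $\gamma$, and so it vanishes.
\end{proof}

The condition in the lemma is the vanishing of Shen's $S$-curvature, and the second half of the next proof is Berwald's classical description of projective metrics with
quadratic geodesic equations (see \cite{CS} for both topics).

\begin{proof}[Proof of Theorem~\ref{rigidity}]
Define $P(x,v)$ by $X\varphi = 2P\varphi$. The constant-speed geodesics satisfy $\ddot x = -2P(x,\dot x)\dot x$, and the equations $\varphi_{x_i} = X\varphi_{v_i}$ for lines
to be geodesics give
\begin{equation}\label{Hamel}
\varphi_{x_i} = P_{v_i}\varphi + P\varphi_{v_i}.
\end{equation}
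The condition of Lemma~\ref{S-lemma} reads $(k+1)P = X\log\sigma$.

If $\varphi$ is Riemannian or locally a normed space, its geodesic equations are quadratic in $\dot x$, so $P = \sum P_i(x)v_i$ is linear. Then (\ref{Hamel}) says that in the
direction $x_i$ the norm changes by the infinitesimal linear map $\Gamma_i v = P_iv + P(v)e_i$. Its trace is $(k+1)P_i$, and so $(k+1)P = X\log\sigma$.

Conversely, assume this identity. Then $P$ is a closed $1$-form, and by (\ref{Hamel}) the metric is invariant under parallel transport for the torsion-free connection
$\partial_i + \Gamma_i$. The curvature of this connection is
$$
R(e_i,e_j)v = Q(e_i,v)e_j - Q(e_j,v)e_i,
$$
where $Q$ is the symmetric form with entries $\partial_iP_j - P_iP_j$. Invariance implies that $d\varphi_v$ annihilates $R(e_i,e_j)v$, that is,
$Q(v,\cdot) \wedge d\varphi_v = 0$. By homogeneity, $Q(v,v)/\varphi^2$ then has zero differential in $v$, so that $Q(v,v) = \kappa(x)\varphi(x,v)^2$.

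If $\kappa$ vanishes identically, the connection is flat and $\varphi$ is constant in its affine charts. Otherwise one tangent norm is Euclidean, and by parallel transport all of
them are. In that case $\varphi$ has constant curvature by Beltrami's theorem.
\end{proof}

Every non-classical solution of Hilbert's fourth problem thus gives rise to a counterexample like the one in \cite{AB}. However, Theorem~\ref{rigidity} uses all the extensions of a
metric, and we have not been able to decide what happens when the ambient space is fixed.

\begin{problem}
Suppose that all hyperplanes of a projective Finsler space of dimension at least three are extremal for the Hausdorff measure. Must the space be Riemannian of constant curvature or
locally isometric to a normed space?
\end{problem}

\end{document}
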